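\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On star bodies with two $\alpha$-equichordal points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{star bodies, convex bodies, equichordal points}

\begin{abstract}
Let $\alpha\in{\mathbb R}$. An interior point of a body is
$\alpha$-equichordal if it divides every chord through it into two parts
whose $\alpha$-th powers have a constant sum. For which $\alpha$ can a
body have two such points? Rychlik showed that $\alpha=1$ is impossible.
We prove that a star body with two $\alpha$-equichordal points exists if
and only if $\alpha<1$, and that for $\alpha<-1$ it can be chosen convex.
\end{abstract}

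\maketitle

\section{Introduction}

Let $d\ge2$ and let $K\subset{\mathbb R}^d$ be a star body with respect
to a point $p$, with radial function $\rho_p$. Given $\alpha\ne0$, the
point $p$ is called \emph{$\alpha$-equichordal} if for some constant $c_p$
$$
\rho_p^\alpha(e)+\rho_p^\alpha(-e)=c_p\qquad\forall e\in S^{d-1}.
$$
For $\alpha=0$ one requires the product $\rho_p(e)\rho_p(-e)$ to be
constant. The following question is in the book of Croft, Falconer and
Guy, \cite[A1]{CFG} (cf.\ \cite[Chapter 6]{Ga}).

\begin{problem}\label{prob}
For which $\alpha$ does there exist a star body, or a convex body, with
two distinct $\alpha$-equichordal points?
\end{problem}

The case $\alpha=1$ is the equichordal problem of Fujiwara \cite{Fu} and
of Blaschke, Rothe and Weitzenb\"ock \cite{BRW}. Wirsing \cite{W} showed
that the boundary of a solution would be analytic, and Sch\"afke and
Volkmer \cite{SV} excluded all but finitely many eccentricities. Rychlik
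\cite{R} proved that there is no solution, even among star bodies.

On the other hand, every interior point of a disc is $0$-equichordal, and
the foci of an ellipse are $(-1)$-equichordal, \cite{K}. Falconer
\cite{Fa} found other convex examples for $\alpha=-1$. For general
$\alpha$, the uniqueness of an analytic solution with prescribed vertices,
should one exist, was studied by Prieto-Mart\'{\i}nez \cite{P}.

We solve Problem \ref{prob} for star bodies.

\begin{theorem}\label{main}
Let $d\ge2$ and $\alpha\in{\mathbb R}$. There exists a star body in
${\mathbb R}^d$ with two distinct $\alpha$-equichordal points if and only
if $\alpha<1$.
\end{theorem}

\begin{theorem}\label{convex}
Let $d\ge2$ and $\alpha<-1$. There exists a convex body in
${\mathbb R}^d$ with two distinct $\alpha$-equichordal points.
\end{theorem}

Thus, for convex bodies the answer is negative for all $\alpha\ge1$ and
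affirmative for all $\alpha\le-1$. We do not decide whether the body can
be convex when $0<|\alpha|<1$.

Iterating chords through the two points alternately is the classical
approach to the problem, and its extension to the complex domain is used
in \cite{W}, \cite{SV}, \cite{R}. Rychlik's argument relies on the
algebraicity of the iteration, which is lost for irrational $\alpha$. We
use a continuity argument in the eccentricity instead. We show that, in a
suitable complex region, the invariant curve issuing from one vertex
cannot acquire a new intersection with its mirror image. The results of
\cite{R} are not used, so the case $\alpha=1$ receives a new proof.

{\bf Notation and basic definitions.} A set $K$ is a \emph{star body with
respect to $p$} if $K=\{p+te:\,e\in S^{d-1},\ 0\le t\le\rho_p(e)\}$, where
$\rho_p$ is positive and continuous. A body with two $\alpha$-equichordal
points is, by definition, a star body with respect to each of them. We
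write $e(\theta)=(\cos\theta,\sin\theta)$. Arguments and powers of complex
numbers are the principal ones.

In Sections \ref{S2} and \ref{S3} we fix $\alpha\ge1$, and for $h>0$ we put
$$
c=h^\alpha+(h+1)^\alpha>1,\qquad \mu=\Big(\frac{h+1}h\Big)^2,\qquad
\psi=\min\Big(\frac\pi\alpha,\frac\pi2\Big).
$$

\section{Auxiliary statements, chains of complex chords}\label{S2}

\subsection{The recurrence}
A \emph{state} is a pair $(r,C)\in{\mathbb C}^2$. With it we associate
$$
w=\frac{r^\alpha}c,\qquad R=(c-r^\alpha)^{1/\alpha},\qquad X=RC,\qquad
E=\frac{1-C}{1+C}.
$$
In the real case $r$ and $R$ are the two parts of a chord, and $C$ is the
cosine of its angle with the line $pq$. Note that $\Re C\ge0$ if and only
if $|E|\le1$, and that $\Re w\le\frac12$ implies $|R|>\frac12$ and
$|\arg R|<\frac\pi{2\alpha}$. We consider the recurrence
\begin{equation}\label{rec}
r_{k+1}^2=R_k^2-2X_k+1,\qquad X_k=1+r_{k+1}C_{k+1}.
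\end{equation}
It implies
\begin{equation}\label{back}
R_k^2=r_{k+1}^2+2r_{k+1}C_{k+1}+1.
\end{equation}
Expressing $C_k$ and $C_{k+1}$ through $R_k$ and $r_{k+1}$ and factoring,
we also get
\begin{equation}\label{E}
E_k=\Big(\frac{\sigma_k-1}{\sigma_k+1}\Big)^2E_{k+1},\qquad
\sigma_k=R_k+r_{k+1}.
\end{equation}

Near $(h,1)$, (\ref{rec}) defines a holomorphic map $\Phi$ that fixes
$(h,1)$ and has eigenvalues $\mu$ and $-\kappa$ there, where
$\kappa=\mu^{(1-\alpha)/2}\le1$. We use Poincar\'e's theorem (see, e.g.,
\cite{CFL}): if $\mu>1$ is an eigenvalue at a fixed point and no $\mu^n$,
$n\ge2$, is one, then every eigenvector for $\mu$ is the derivative at $0$
of a unique holomorphic germ $\Gamma$ through this point with
$\Phi(\Gamma(z))=\Gamma(\mu z)$. In our case
\begin{equation}\label{germ}
\Gamma(z)=\big(h+z,\ 1-\sqrt\mu\,(1+\kappa/\mu)z\big)+O(z^2).
\end{equation}
This germ is real for real $z$ and depends analytically on $h$.

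\begin{definition}
A \emph{chain} at $z\in{\mathbb C}$ is a sequence $(r_k,C_k)_{k\le0}$
satisfying (\ref{rec}), equal to $\Gamma(\mu^kz)$ for all sufficiently
negative $k$, and such that
$$
r_k\ne0,\quad|\arg r_k|\le\psi,\quad\Re C_k\ge0\quad(k\le0),\qquad
\Re w_k\le\tfrac12\quad(k<0).
$$
The chain is \emph{critical} if $\Re w_0\ge\frac12$.
\end{definition}

Deleting the last state gives a chain at $z/\mu$, and conjugation gives a
chain at $\bar z$. A critical chain has $\Re r_0>0$ and $z\ne0$.

\begin{lemma}\label{reduction}
If a planar star body has two $\alpha$-equichordal points, then a critical
chain exists for some $h>0$.
\end{lemma}

\begin{proof}
Let the points be $p=(0,0)$ and $q=(1,0)$. Define $f,g>0$ by requiring
that $p-f(\theta)e(\theta)$ and $q+g(\theta)e(\theta)$ lie on the
boundary. For $r>0$ and $0<\theta\le\frac\pi2$ write
$(1,0)+re(\theta)=Re(\theta')$, so that $0<\theta'<\theta$. Then
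\begin{equation}\label{fg}
r=g(\theta)\ \Rightarrow\ f^\alpha(\theta')=c_p-R^\alpha,\qquad
r=f(\theta)\ \Rightarrow\ g^\alpha(\theta')=c_q-R^\alpha.
\end{equation}

Suppose that $f(0)>g(0)$. Since $\alpha\ge1$,
$$
c_p=f^\alpha(0)+(g(0)+1)^\alpha\le g^\alpha(0)+(f(0)+1)^\alpha=c_q.
$$
Hence $f\le g$ at one of the angles $\pm\frac\pi2$, and after a reflection
we may take it to be $\frac\pi2$. Let $\theta$ be the first positive zero
of $f-g$. Then (\ref{fg}) gives $f(\theta')\le g(\theta')$, a
contradiction. The case $f(0)<g(0)$ is symmetric. Thus $f(0)=g(0)=h$ for
some $h$, and $c_p=c_q=c$.

We may assume that $f^\alpha(\frac\pi2)\ge\frac c2$. Start from
$\theta_0=\frac\pi2$, $r_0=f(\frac\pi2)$ and apply the two rules
(\ref{fg}) alternately. We obtain a real solution $(r_k,\cos\theta_k)$,
$k\le0$, of (\ref{rec}). Since
$\cot\theta_{k-1}=\cot\theta_k+(r_k\sin\theta_k)^{-1}$, it tends to
$(h,1)$ as $k\to-\infty$. By (\ref{E}), $E_k\to0$ geometrically.

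The image of $\Gamma$ is a graph $r=G(E)$. As it is invariant, $\Phi$
multiplies $\delta=r-G(E)$ by an analytic function $m(\delta,E)$. On the
line $E=0$ the map is $r\mapsto R-1$, and $|dR/dr|\le1$ for real $r$ near
$h$. So $|m|\le1+O(|E|)$ at real points, and
$|\delta_k|\le\mathrm{const}\,|\delta_j|$ for all sufficiently negative
$j<k$. Letting $j\to-\infty$ we get $\delta_k=0$. Our solution, truncated
at the first index with $w_k\ge\frac12$, is therefore a critical chain.
\end{proof}

\subsection{Inequalities along a chain}
Whenever $r_k$ and $R_k$ have positive real parts, we write
$$
r_k=u_k(1+it_k),\qquad R_k=U_k(1-is_k),\qquad C_k=x_k-iy_k,\qquad
J_k=-\Im X_k.
$$
The real and imaginary parts of (\ref{rec}) and (\ref{back}) give
\begin{gather}
J_k=U_k(y_k+s_kx_k)=u_{k+1}(y_{k+1}-t_{k+1}x_{k+1})
=U_k^2s_k+u_{k+1}^2t_{k+1},\label{J}\\
\Re X_k=U_k(x_k-s_ky_k)=1+t_{k+1}J_k+u_{k+1}x_{k+1}(1+t_{k+1}^2),
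\label{ReX}\\
U_k^2(1-s_k^2-2s_kt_{k+1})=1+(1+t_{k+1}^2)(u_{k+1}^2+2u_{k+1}x_{k+1}).
\label{U}
\end{gather}

\begin{lemma}\label{cone}
Every chain at $z$ has the following properties.
\begin{enumerate}
\item[(a)] For $k<0$ we have $x_k>0$, and $0<|E_k|<|E_{k+1}|$ if $z\ne0$.
\item[(b)] If $z$ is real, then all states are real, except that for
$\alpha\le2$ the numbers $r_0$, $C_0$ may both be purely imaginary.
\item[(c)] If $\Im z>0$, then $u_k>0$, $t_k>0$ and
$y_k\ge(u_k+x_k)t_k$. If, in addition, $\Re w_k\le\frac12$, then
$s_k\ge0$, $J_k>0$, and
$\Im(R_k^2-2X_k+1)\ge2U_kx_kt_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (\ref{E}), since $\Re\sigma_k>0$. If a state is
real, then $r^2$ and $rC$ are real for the next one. Together with (a)
this gives (b).

We prove (c) by induction. By (\ref{germ}), $u_k,t_k>0$ for very negative
$k$. Assume this up to the index $k$. Then $\arg w_{k-1}\in(0,\pi]$, so
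$s_{k-1}\ge0$, and (\ref{J}) yields $y_k\ge(u_k+x_k)t_k$.

Let $\Re w_k\le\frac12$, $\gamma=\arg r_k$ and $\chi=-\arg R_k$. The
triangle $0,1,w_k$ has angles $\alpha\gamma$ at $0$ and $\alpha\chi$ at
$1$. Hence $0\le\chi\le\gamma$ and
$|r_k|^\alpha\sin\alpha\gamma=|R_k|^\alpha\sin\alpha\chi$. The function
$\sin\alpha\gamma/\sin^\alpha\gamma$ does not increase on
$(0,\frac\pi\alpha)$. Therefore $|r_k|\sin\gamma\ge|R_k|\sin\chi$ (this
is trivial if $\chi=0$), that is, $u_kt_k\ge U_ks_k$. It follows that
$$
\tfrac12\Im(R_k^2-2X_k+1)=U_k(y_k+s_kx_k-U_ks_k)\ge U_kx_kt_k.
$$
For $k<0$ this is positive, so $u_{k+1},t_{k+1}>0$.
\end{proof}

Consequently, if $\Re r_0>0$, then (\ref{U}) gives for all $k<0$
\begin{equation}\label{size}
|s_k|<1,\qquad|r_{k+1}|^2\le U_k^2-1,\qquad
|R_{k+1}|^\alpha\le|R_k|^\alpha+c.
\end{equation}

\subsection{Chains that reach the angle $\psi$}
For $\alpha>2$ the next lemma will keep the chains of interest away from
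the constraint $|\arg r_k|\le\psi$. We will use that
$\theta^{-1}\log\cos\theta$ decreases on $(0,\frac\pi2)$. In particular,
\begin{equation}\label{pow}
(\Re R^a)^{1/a}\ge(\Re R^\alpha)^{1/\alpha}\qquad
\textrm{if}\quad 0<a\le\alpha,\quad|\arg R|<\tfrac\pi{2\alpha}.
\end{equation}

\begin{lemma}\label{resonance}
Let $\alpha>2$, and let $|\arg r_j|=\psi$ for some state of a chain. Then
$\Re w_0<0$. If $j<0$, then $R_0^2-2X_0+1$ is not the square of a non-zero
number with argument in $[-\frac\psi2,\frac\psi2]$.
\end{lemma}

\begin{proof}
The case $j=0$ is trivial. Let $j<0$. By Lemma \ref{cone}(b) we may assume
that $\Im z>0$. \emph{In this proof we shift the indices}, so that the
given state has index $0$ and the last one has index $N\ge1$. Put
$$
T=\tan\psi,\qquad\tau_k=x_k/y_k,\qquad\zeta_k=t_k\tau_k\in[0,1).
$$
By Lemma \ref{cone}, (\ref{J}) and (\ref{ReX}),
\begin{equation}\label{tau}
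x_k\ge u_k\zeta_k,\qquad\tau_k\ge\Re X_k/J_k\ge\tau_{k+1}+t_{k+1}.
\end{equation}

{\it Step 1: the first two states.} We have $t_0=T$, and $R=R_0$ is
positive with $R^\alpha=c+|r_0|^\alpha$. Set
$$
\xi=\frac{x_0}R,\quad\eta=\frac{y_0}R,\quad\varepsilon=\frac1{R^2},\quad
\varrho=\frac{|r_0|}R,\quad\beta=\frac{(c/2)^{1/\alpha}}R,\quad
A=\varrho\cos\psi+\xi.
$$
Then $2\beta^\alpha+\varrho^\alpha=1$, and $\eta\ge AT$ by Lemma
\ref{cone}. Also $J_0=R^2\eta=u_1^2t_1$. The real part of (\ref{rec}),
combined with (\ref{ReX}), gives
$u_1^2=R^2-Rx_0-u_1x_1(1+t_1^2)$. From this, (\ref{tau}) and (\ref{ReX}),
\begin{equation}\label{first}
u_1^2(1+\zeta_1)\le R^2(1-\xi),\qquad
t_1\ge\frac{(1+\zeta_1)\eta}{1-\xi},\qquad
\xi\ge\varepsilon+(t_1+\tau_1)\eta.
\end{equation}
By (\ref{pow}) and (\ref{back}),
$\beta^2R^2\le\Re R_{-1}^2=\Re\big((r_0+C_0)^2+1-C_0^2\big)$, so that
$\beta^2\le A^2+\varepsilon+\eta^2-\xi^2$. Using (\ref{first}) and
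$t_1\le T$, we obtain
\begin{equation}\label{three}
A\le1-\xi,\qquad A^2T^2\le\xi(1-\xi),\qquad\beta^2\le A^2+\xi(1-\xi).
\end{equation}

{\it Step 2: necessarily $\alpha>6$.} By (\ref{three}), $\beta^2$ is at
most $1-\xi$ and at most $\xi(1-\xi)/\sin^2\psi$. Since $A\ge\xi$, we also
have $\xi\le\cos^2\psi$. Using the first bound if $\xi\ge\sin^2\psi$ and
the second one otherwise, we find $\beta\le\cos\psi$. Moreover,
$$
\varrho\cos\psi\le\cot\psi\sqrt{\xi(1-\xi)}-\xi
\le\frac{1-\sin\psi}{2\sin\psi}=\frac{\cos^2\psi}{2\sin\psi(1+\sin\psi)}.
$$
If $\alpha\le6$, this gives $\varrho\le\frac23\cos\psi$, and so
$1\le(2+(\frac23)^\alpha)\cos^\alpha\frac\pi\alpha$. But the right-hand
side is at most $\frac38$ for $\alpha\le3$, and at most
$\frac{62}{27}\cdot\frac{27}{64}<1$ for $3\le\alpha\le6$. Thus $\alpha>6$
and $9.8\,\alpha^{-2}\le T^2\le\frac13$.

{\it Step 3: the quantity $\lambda=A/\sqrt{1-\xi}$.} One of the numbers
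$\beta^\alpha$, $\varrho^\alpha$ is at least $\frac13$. In the first case
we use $\lambda^2\ge\frac{\beta^2}{1-\xi}-\xi\ge2\beta-1$. In the second
case $\varrho(1+\cos\psi)\ge1$ and $\xi\ge\varrho^2\sin^2\psi$, whence
$\lambda\ge A\ge\varrho$. In both cases
$$
\lambda^2\ge2\cdot3^{-1/\alpha}-1\ge1-\frac{2.2}\alpha+\frac{1.1}{\alpha^2}
\ge\Big(1-\frac9{8\alpha}\Big)^2.
$$
The function $(1-\frac98a)^2(1+\pi^2a^2)$ decreases on $[0,\frac16]$, and
$(1-\frac9{8\alpha})^\alpha$ increases with $\alpha$. Evaluating at
$\alpha=6$ we get
$$
\lambda\ge\tfrac{13}{16},\qquad\lambda^{-\alpha}\le3.5,\qquad
\lambda^2(1+T^2)\ge0.84.
$$
By (\ref{first}) and (\ref{three}),
$1-\lambda^2\ge\xi\ge\varepsilon+\lambda^2T^2+\tau_1\eta$. In particular,
$(1-\xi)/\lambda^2\le\frac{1+T^2}{0.84}-T^2<1.26$. Therefore
\begin{equation}\label{start}
t_1\ge0.89\,(1+\zeta_1)T,\qquad\varepsilon\le0.16-\tau_1\eta,\qquad
\eta\ge\lambda^2T\ge0.66\,T.
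\end{equation}

{\it Step 4: the later states.} For $1\le l\le N$ put
$M_l=(l+1)^{1/\alpha}R$ and $v_l=y_l/(M_lT)$. By (\ref{size}),
$U_l\le M_l$. From (\ref{J}), (\ref{U}), (\ref{tau}) and (\ref{first}),
$$
y_1(1-\zeta_1)\ge\lambda RT\sqrt{1+\zeta_1},\qquad
y_l(1-\zeta_l)\ge y_{l-1}\sqrt{1+\zeta_l}.
$$
Since $\sqrt{1+\zeta}/(1-\zeta)\ge e^{3\zeta/2}$, it follows that
\begin{equation}\label{v}
1-v_l\le-\log v_l\le\frac{\log(3.5(l+1))}\alpha-\frac32\sum_{m=1}^l\zeta_m.
\end{equation}
The angles of the triangle $0,1,w_l$ at $0$ and $1$ add up to at most
$\pi$, so $s_l\le T-t_l$. For $l<N$, (\ref{J}) and $u_{l+1}\le U_l$ now
give $t_{l+1}\ge y_l/U_l-s_l\ge t_l-(1-v_l)T$. Hence
$$
t_{L+1}\ge D_LT\quad(0\le L<N),\qquad\textrm{where}\quad
D_L=\frac{t_1}T-\sum_{l=1}^L(1-v_l).
$$
We claim that
\begin{equation}\label{D}
D_1\ge0.61,\qquad D_L\ge0.65\quad(2\le L\le N).
\end{equation}
The first bound holds because $v_1\ge2^{-1/\alpha}\lambda>0.72$. For the
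second we may assume by induction that $t_2,\dots,t_L\ge0.6\,T$. Then
(\ref{tau}) gives $\zeta_m\ge0.36(L-m)T^2$ and $\zeta_1\ge0.53(L-1)T^2$.
With $a_L=\log(3.5^L(L+1)!)$, (\ref{start}) and (\ref{v}) yield
\begin{align*}
D_L&\ge0.89-\frac{a_L}\alpha+0.89\,\zeta_1+\frac32\sum_{m=1}^L(L-m+1)\zeta_m\\
&\ge0.89-\frac{a_L}\alpha+\frac{b_L}{\alpha^2}\ge0.89-\frac{a_L^2}{4b_L},
\end{align*}
where $b_2=20$, $b_3=55$ (only $\zeta_1$ is needed for these), and
$b_L=\frac74(L^3-L)$ for $L\ge4$. We have $a_2<4.3$ and $a_3<7$. For
$L\ge4$ the inequality of means gives
$$
\frac{a_L^2}{4b_L}\le\frac{L\log^2(1.75(L+3))}{7(L^2-1)},
$$
which decreases in $L$ and is less than $0.24$ at $L=4$. Thus
$a_L^2/(4b_L)<0.24$ for all $L\ge2$, and (\ref{D}) follows. In particular,
$t_N\ge0.6\,T>\tan\frac\psi2$, that is, $\Re w_N<0$.

{\it Step 5: the last assertion.} Suppose that
$R_N^2-2X_N+1=u^2(1+it)^2$ with $u>0$ and $|t|\le\tan\frac\psi2$. Write
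$U=U_N$ and $s=s_N=\omega T$, so that $\omega\le1-t_N/T\le0.4$. Comparing
imaginary and real parts, and using $\Re X_N\ge-sJ_N$, we get
$$
J_N=U^2s+u^2t,\qquad u^2(1-t^2-2st)\le U^2(1+s^2)+1.
$$
If $t\ge0$, then $1-t^2\ge2t/T$. So, for either sign of $t$,
$$
y_N\le\frac{J_N}U\le Us+\frac T{2(1-sT)}\Big(U(1+s^2)+\frac1U\Big).
$$
By (\ref{pow}) we have $U\ge1$, and the right-hand side does not decrease
when $U$ is replaced by $M_N\ge R$. Dividing by $M_NT$ we obtain
$$
D_N\le v_N-\omega\le\frac{1+\omega^2T^2+\varepsilon}{2(1-\omega T^2)}.
$$
If $N=1$, then $\omega\le0.11$ and $\varepsilon\le0.16$, and the fraction
is less than $0.605$. If $N\ge2$, then $\tau_1\ge0.6\,T$, so
$\varepsilon\le0.16-0.39\,T^2$ by (\ref{start}). The fraction is then at
most $(1.16-0.23\,T^2)/(2-0.8\,T^2)<0.63$. Both cases contradict
(\ref{D}).
\end{proof}

\section{Auxiliary statements, the continuity argument}\label{S3}

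Our goal is to show that there are no critical chains. To obtain a
property that is stable in $h$, we exclude at the same time certain
intersections of the invariant curve with its mirror image.

\subsection{Matched pairs}
A chain with $\Re r_0>0$ is determined by $(z,h)$. Its states extend to
functions of nearby $(z,h)$ that satisfy (\ref{rec}) and are continuous,
and holomorphic in $z$. Indeed, only finitely many steps lie outside the
domain of $\Gamma$, and $\Re r_k>0$ at each of them. If $\Re w_0<1$, the
same is true of $X_0$ and of $V_0=R_0^2-X_0$.

Consider two chains, at $z$ and $z'$, for the same $h$, with
$\Re w_0\le\frac12$ and $\Re w_0'\le\frac12$. Primes refer to the second
chain. The equations
\begin{equation}\label{match}
X_0+X_0'=1,\qquad V_0=V_0'
\end{equation}
say precisely that $(R_0',-C_0')$ follows $(r_0,C_0)$ in the sense of
(\ref{rec}). By symmetry, they also say that $(R_0,-C_0)$ follows
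$(r_0',C_0')$. This has the following consequence.

\smallskip
\noindent(O) \emph{If (\ref{match}) holds and $\Re C_0=0$, then appending
$(R_0,-C_0)$ to the second chain gives a critical chain, whose last value
of $w$ is $1-w_0$. In particular, $\Re C_0'>0$.}

\begin{definition}
Two such chains form a \emph{matched pair} if $\Re r_0>0$, $\Re r_0'>0$,
and $(z,z')$ is a zero of the holomorphic map
$$
F_h(z,z')=\Big(X_0(z)+X_0(z')-1,\ \frac{V_0(z)-V_0(z')}{z-z'}\Big).
$$
For $z=z'$ the quotient is the derivative. We call $h$ \emph{bad} if there
is a critical chain or a matched pair for $h$.
\end{definition}

\begin{lemma}\label{strict}
In a critical chain, and in both chains of a matched pair,
$|\arg r_k|<\psi$ for all $k$. In a matched pair, $z,z'\notin(-\infty,0]$.
\end{lemma}

\begin{proof}
For $\alpha\le2$ the first claim follows from Lemma \ref{cone}. For
$\alpha>2$, Lemma \ref{resonance} leaves only the case of a matched pair
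with $|\arg r_0|=\psi$. Then $R_0$ is real, while $z$ and $X_0$ are not.
Hence $X_0'$ and $z'$ are not real. Since $R_0'^2-2X_0'+1=R_0^2$ is real,
Lemma \ref{cone}(c) gives $\Re C_0'=0$. By (O) the first chain extends to
a critical one, contrary to Lemma \ref{resonance}.

Let $z\le0$ in a matched pair. The first chain is real, and $E_0\le0$ by
(\ref{germ}) and (\ref{E}). So $X_0\ge R_0>\frac12$. As $X_0'$ is real,
the second chain is real too. By (\ref{match}),
$R_0'^2-X_0'^2=R_0^2-X_0^2\le0$. Hence $X_0'\ge R_0'>\frac12$, which
contradicts $X_0+X_0'=1$.
\end{proof}

\subsection{The set of bad parameters}

\begin{lemma}\label{closed}
The set of bad $h$ is closed in $(0,\infty)$. For fixed $h$ the critical
chains form a compact set. So do the matched pairs, provided no chain has
$\Re w_0>\frac12$.
\end{lemma}

\begin{proof}
Take a sequence of critical chains, or of matched pairs, with parameters
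tending to $h>0$. By (\ref{size}), $\Re\sigma_k\ge|R_k|/\sqrt2$ and
$|\sigma_k-1|\le4|R_k|$. Hence (\ref{E}) gives
$$
|E_{k+1}|\ge\Big(1+\frac1{6|R_k|}\Big)|E_k|.
$$
If $|z|$ is large, choose $k_0<0$ with $\mu^{k_0}z$ in a fixed small
annulus about $0$. Then $|E_{k_0}|$ is bounded below, and
$|R_k|=O(k-k_0+1)$ for $k\ge k_0$ by (\ref{size}). Since $|E_0|\le1$ and
the harmonic series diverges, $k_0$ is bounded. Thus $z$ and all $r_k$,
$R_k$ are bounded.

The $C_k$ are bounded as well. For $k<0$, and for $k=0$ in a matched pair,
this follows from the first equation (\ref{rec}). For $k=0$ in a critical
chain it follows from the second one, as $|r_0|>\frac12$.

Pass to a convergent subsequence. If $r_{k+1}\to0$, then $C_k\to1$ by
(\ref{rec}) and (\ref{back}). Then $z\to0$ by Lemma \ref{cone}(a), and so
$r_{k+1}\to h$, which is absurd. Hence the limits are chains, and a limit
of critical chains is critical.

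A limit of matched pairs satisfies (\ref{match}). It is a matched pair
unless, say, $\Re r_0=0$. In that case $\Re C_0=0$ and $\Re w_0\le0$ by
Lemma \ref{cone}, and (O) provides a chain whose last value of $w$ has
real part at least $1$.
\end{proof}

\begin{lemma}\label{open}
The set of bad $h$ is open.
\end{lemma}

\begin{proof}
Suppose that a chain has $|\arg r_k|<\psi$ for $k\le0$ and
$\Re w_k<\frac12$ for $k<0$. For nearby $(z,h)$ the continued sequence
then satisfies all requirements on a chain, except possibly
$\Re C_0\ge0$. Also, $w_0$ and $C_0$ are not both constant in $z$, because
they determine all earlier states through (\ref{rec}) and (\ref{back}).

Let $h$ be bad. If there are critical chains, choose one with minimal
$|E_0|$ and, subject to this, with maximal $\Re w_0$. By Lemma
\ref{cone}(a) none of its truncations is critical. In view of Lemma
\ref{strict}, the previous paragraph applies to it.

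{\it Case 1: this chain has $\Re C_0>0$.} If $w_0$ were constant, we could
decrease $|E_0|$ by moving $z$. So $w_0$ is an open map, and some nearby
$z$ has $\Re w_0>\frac12$ and $\Re C_0>0$. These inequalities persist for
all parameters close to $h$, which are therefore bad.

{\it Case 2: this chain has $\Re C_0=0$, or there are no critical chains.}
We claim that
\begin{equation}\label{weak}
\textrm{every critical chain for $h$ has $\Re C_0=0$ and
$\Re w_0=\tfrac12$.}
\end{equation}
Otherwise the chosen chain has $\Re w_0>\frac12$. Minimality of $|E_0|$
then forces $C_0$ to be constant near $z$, and maximality forces $w_0$ to
be constant, which is impossible. By (\ref{weak}) and Lemma
\ref{cone}(a), every chain for $h$ has $\Re w_k<\frac12$ for $k<0$.

The set $\Sigma$ of matched pairs for $h$ is compact by Lemma
\ref{closed}. It is also non-empty. Indeed, a critical chain at $z$ has
$(R_0,-C_0)=(\bar r_0,\bar C_0)$, so it is matched with its conjugate
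truncation at $\bar z/\mu\ne z$. By Lemma \ref{strict} the function
$$
\Theta(z,z')=(\arg z)^2+(\arg z')^2
$$
is continuous on $\Sigma$. Fix a pair $(z,z')\in\Sigma$ maximizing it. By
(O) we may assume that $\Re C_0'>0$.

Let $(z_1,z_1',h_1)$ be close to $(z,z',h)$, with $F_{h_1}(z_1,z_1')=0$.
We claim that \emph{for $h_1$ there is either a chain with
$\Re w_0>\frac12$, or a matched pair at which $\Theta$ equals
$\Theta(z_1,z_1')$.} Assume that the first alternative fails, and consider
the continued sequences at $z_1$ and $z_1'$. The second one is a chain.

If $\Re C_0\ge0$, the first one is a chain too, and they form a matched
pair. If $\Re C_0<0$, delete the last state of the first sequence and
append $(R_0,-C_0)$ to the second. We get chains at $z_1/\mu$ and
$\mu z_1'$. The appended state has $R=r_0$ and $X=-r_0C_0$, so the new
chains satisfy (\ref{match}). They are distinct, since $\Re C_0$ is close
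to $0$ and $\Re C_{-1}$ is not. Hence they form a matched pair, and the
claim is proved.

For $h_1=h$ the claim and (\ref{weak}) show that $\Theta$ has a local
maximum at $(z,z')$ on the analytic set $\{F_h=0\}$. But $\Theta$ is
strictly plurisubharmonic, so it has no local maximum on an analytic
curve. Thus $(z,z')$ is an isolated zero of $F_h$. By Rouch\'e's theorem
in ${\mathbb C}^2$, the map $F_{h_1}$ has a zero near $(z,z')$ for every
$h_1$ close to $h$. By the claim, all these $h_1$ are bad.
\end{proof}

\begin{lemma}\label{small}
If $h$ is small enough, then it is not bad.
\end{lemma}

\begin{proof}
We first show that $\sup_k|r_k|\to0$ as $h\to0$, uniformly over chains
with $\Re r_0>0$. If $\alpha=1$, then $U_k\le c$ and
$|r_{k+1}|^2\le c^2-1$ by (\ref{size}).

Let $\alpha>1$, let $\delta$ be small and $h\le\delta^\alpha$. Suppose
that $|r_k|\le\delta$ and $k\le-2$. By (\ref{size}), $r_{k+1}$ and
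$r_{k+2}$ tend to $0$ with $\delta$. So $\sigma_{k+1}$ is close to $1$,
and by (\ref{E}) so is $C_{k+1}$. Now
$$
r_{k+1}(r_{k+1}+2C_{k+1})=R_k^2-1=O(\delta^\alpha)
$$
gives $|r_{k+1}|\le\delta$. By induction $|r_k|\le\delta$ for all $k<0$,
and (\ref{size}) takes care of $r_0$.

Hence there are no critical chains for small $h$. In a matched pair we
have, uniformly as $h\to0$,
$$
r_k\to0,\quad R_k\to1\quad(k\le0),\qquad C_k\to1\quad(k<0),\qquad
C_0\to\tfrac12,
$$
the last by (\ref{match}). The same holds for the second chain.

Let $\Delta$ denote the divided difference between $z$ and $z'$. By
(\ref{germ}), $|\Delta r_k|\le|\Delta C_k|\ne0$ for very negative $k$.
Assume this for some $k<0$. Since $|dR/dr|\le2$ in a small right
half-disc, $|\Delta R_k|\le2|\Delta r_k|$. Applying $\Delta$ to the first
equation (\ref{rec}) and to (\ref{back}), we get
\begin{gather*}
o(1)\Delta r_{k+1}=o(1)\Delta R_k-(2+o(1))\Delta C_k,\\
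(2+o(1))\Delta R_k=(2C_{k+1}+o(1))\Delta r_{k+1}+o(1)\Delta C_{k+1}.
\end{gather*}
The first line shows that $\Delta r_{k+1}\ne0$ and that $\Delta C_k$ and
$\Delta R_k$ are $o(1)\Delta r_{k+1}$. The second then gives
$\Delta r_{k+1}=o(1)\Delta C_{k+1}$, and the induction continues. In the
end $\Delta V_0=-(1+o(1))\Delta C_0\ne0$, contrary to $F_h(z,z')=0$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{convex}}

It is enough to treat $d=2$. Indeed, the section of a body by a
$2$-dimensional plane through $p$ and $q$ inherits both
$\alpha$-equichordal points. Conversely, our planar examples are symmetric
in the line $pq$ and can be rotated about it.

\subsection{The case $\alpha\ge1$}
By Lemmas \ref{closed}, \ref{open} and \ref{small}, the bad parameters
form a closed and open proper subset of $(0,\infty)$. So there are none.
By Lemma \ref{reduction}, no star body has two $\alpha$-equichordal
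points.

\subsection{The case $\alpha<1$}
For $\alpha=0$ we take a disc. Let $\alpha\ne0$ and
$\varphi(r)=(2-r^\alpha)^{1/\alpha}$. This is an involution near $r=1$
with $\varphi'(1)=-1$. Put $q=(0,0)$ and $p=(-\varepsilon,0)$, where
$\varepsilon>0$ is small, and define near the unit circle
$$
\Psi(x)=\varphi(|x-p|)\,\frac{x-p}{|x-p|}.
$$
For $\varepsilon=0$ this is an involution fixing the circle pointwise. In
polar coordinates about $q$ we therefore have
$\Psi^2=\mathrm{id}+\varepsilon W+O(\varepsilon^2)$, with all derivatives,
where
$$
W=-\Big(\frac1r+\frac1{\varphi(r)}\Big)\sin\theta\,\partial_\theta
+\Big(1-\Big(\frac{\varphi(r)}r\Big)^{\alpha-1}\Big)\cos\theta\,\partial_r.
$$

We let $\Psi$ act on graphs $r=r(\theta)$, $|\theta|<2$, and record the
data $(\theta,r,m)$, where $m=\sin\theta\,dr/d\theta$. If
$\Psi=(\tilde\theta,\tilde r)$, then
$$
\tilde m=\frac{\sin\tilde\theta}{\sin\theta}\cdot
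\frac{\tilde r_\theta\sin\theta+\tilde r_r\,m}
{\tilde\theta_\theta+m\,\tilde\theta_r/\sin\theta}.
$$
Since $\tilde\theta=0$ for $\theta=0$, this action is smooth also at
$\theta=0$. The last denominator is the derivative of $\tilde\theta$ along
the graph, and it equals $1+O(\varepsilon)$ for bounded $m$. The lifted
field $W$ has the equilibrium $(0,1,0)$, with eigenvalues
$$
-2,\qquad2(\alpha-1),\qquad2(\alpha-1),
$$
all negative. The trajectory of $(\frac\pi2,1,0)$ tends to it along the
line $r=1$, $m=0$, which $\Psi$ fixes pointwise when $\varepsilon=0$.

In a suitable Euclidean norm, and for small $\varepsilon$, the lift of
$\Psi^2$ is a contraction of any prescribed small ball about the
equilibrium into itself. By the convergence of Euler's method, orbits
starting within $O(\varepsilon)$ of $(\frac\pi2,1,0)$ enter this ball
after $O(1/\varepsilon)$ steps. Until then they stay within
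$O(\varepsilon)$ of the trajectory. Consequently, these orbits of $\Psi$
keep $(r,m)$ close to $(1,0)$ and converge uniformly to the unique fixed
point in the ball. By symmetry this point has $\theta=0$.

Let $\Lambda_0$ be the short arc from $(-\varepsilon,1)$ to $(0,1)$ of the
circle centered at $(p+q)/2$. Its data are within $O(\varepsilon)$ of
$(\frac\pi2,1,0)$, and $\Psi(-\varepsilon,1)=(0,1)$. Hence the arcs
$\Psi^k(\Lambda_0)$, $k\ge1$, are joined end to end. Together with their
limit point they form a continuous graph
$$
\Lambda=\{\rho(\theta)e(\theta):\,0\le\theta\le\tfrac\pi2\},\qquad
\rho(\tfrac\pi2)=1.
$$
Since $\Psi(\Lambda_0\cup\Lambda)=\Lambda$, we also have
$$
\Lambda_0\cup\Lambda=\{p+\varphi(\rho(\theta))e(\theta):\,
0\le\theta\le\tfrac\pi2\}.
$$

Let $S$ be the reflection interchanging $p$ and $q$, so that
$S\Lambda_0=\Lambda_0$. By the last two formulas, the $S$-invariant curve
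$\Lambda\cup\Lambda_0\cup S\Lambda$ is a radial graph about $q$ over
$[0,\pi]$. Its radii at the angles $\theta$ and $\pi-\theta$ are
$\rho(\theta)$ and $\varphi(\rho(\theta))$. Together with its mirror image
in the line $pq$ it bounds a star body $K$ for which $q$ is
$\alpha$-equichordal, with $c_q=2$. Since $SK=K$, the same holds for $p$.
This proves Theorem \ref{main}.

\subsection{The case $\alpha<-1$}
We show that the same body $K$ is convex for small $\varepsilon$. Repeat
the argument with the data $(\theta,r,dr/d\theta,d^2r/d\theta^2)$. The
eigenvalues at the equilibrium $(0,1,0,0)$ are now
$$
-2,\qquad2(\alpha-1),\qquad2\alpha,\qquad2(\alpha+1),
$$
and they are again negative. Hence all the arcs $\Psi^k(\Lambda_0)$ have
curvature close to $1$.

The slopes of $\Lambda_0$ at $(-\varepsilon,1)$ and $(0,1)$ are
$\frac\varepsilon2$ and $-\frac\varepsilon2$, and the differential of
$\Psi$ at $(-\varepsilon,1)$ is $\mathrm{diag}(1,-1)$. So consecutive arcs
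have a common tangent. By symmetry the fixed point has $dr/d\theta=0$, so
$\partial K$ is $C^1$ at its two points on the line $pq$ as well. Thus
$\partial K$ is a simple closed $C^1$ curve whose tangent turns
monotonically, and $K$ is convex. This proves Theorem \ref{convex}.

\end{document}
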